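\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\def\Zd{\mathbb{Z}^d}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\cE{\mathcal{E}}
\def\cC{\mathcal{C}}
\def\eps{\varepsilon}
\def\lr{\leftrightarrow}
\DeclareMathOperator{\Capa}{Cap}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Surface tension and maximal flows in high dimensions]{Surface tension and maximal flows of near-critical percolation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the surface tension and the flow constant of high-dimensional percolation are both of order $(p-p_c)^{5/2}$ as $p\searrow p_c$. More precisely, for $p\ge p_c$ close to $p_c$, the number of edge-disjoint open crossings of a box of side $n$ has order $n^{d-6}+(p-p_c)^{5/2}n^{d-1}$, and so does minus the logarithm of the probability that there is no crossing. This also gives the near-critical order of the Wulff constant for large finite clusters and of the anchored isoperimetric constant. We need only $d>6$ and mean-field decay of the critical two-point function. The proof combines an expansion of a minimal cut at one of its bonds with a growth estimate for the capacity of a cluster.
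\end{abstract}

\maketitle

\section{Introduction}

\paragraph{\bf Percolation.}
Let every nearest-neighbour bond of $\Zd$ be \emph{open} with probability $p$, independently, and denote the resulting law by $\P_p$. We write $x\lr y$ if an open path joins $x$ and $y$. The cluster of $x$ is $\cC(x)$, and $\cC_D(x)$ is its cluster when only bonds with both endpoints in $D\subset\Zd$ may be used. Let $\theta(p)=\P_p(|\cC(0)|=\infty)$ and $p_c=\inf\{p:\theta(p)>0\}$. The \emph{critical two-point function} is
\[ \tau(x,y):=\P_{p_c}(x\lr y). \]
We set $\Lambda_n=[-n,n]^d\cap\Zd$ and $\langle x\rangle=1+\|x\|_\infty$.

\medskip
\paragraph{\bf Spread-out percolation.}
In the \emph{spread-out model} the bonds are all pairs $\{x,y\}$ with $0<\|x-y\|_\infty\le L$, for a fixed $L$. The two models are treated together, with $L=1$ in the nearest-neighbour case.

\subsection{Assumptions}
Our only assumption is that $d>6$ and
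\begin{equation}\label{eq:ass}
 c\langle x\rangle^{2-d}\le\tau(0,x)\le C\langle x\rangle^{2-d},\qquad x\in\Zd .
\end{equation}
It holds for the nearest-neighbour model when $d\ge11$ \cite{Hara,FH}, and for the spread-out model when $d>6$ and $L$ is large \cite{HHS}. It implies that
\begin{equation}\label{eq:conv}
 \sum_{z}\tau(x,z)\tau(z,y)\le C\langle x-y\rangle^{4-d},\qquad
 \nabla:=\sum_{y,z}\tau(0,y)\tau(y,z)\tau(z,0)<\infty .
\end{equation}

We use three published consequences of \eqref{eq:ass}. Chatterjee and Hanson \cite{CH} proved that
\begin{equation}\label{eq:CH}
 \P_{p_c}\big(z\in\cC_{\Lambda_{2m}}(0)\big)\ge c\langle z\rangle^{2-d},\qquad z\in\Lambda_m,\ m\ge1 .
\end{equation}
The one-arm bound of Kozma and Nachmias \cite{KN11} was extended in \cite{CHS,HMS} to
\begin{equation}\label{eq:arm}
 \P_s\big(\cC(0)\not\subset\Lambda_m\big)\le Cm^{-2}e^{-cm\sqrt{p_c-s}},\qquad p_c/2\le s\le p_c,\ m\ge1 .
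\end{equation}
Finally, let $\mathcal B(\ell)$ be the set of vertices joined to $0$ by an open path of at most $\ell$ bonds. Then \cite{KN09}
\begin{equation}\label{eq:int}
 \E_{p_c}|\mathcal B(\ell)|\le C\ell,\qquad \P_{p_c}\big(\mathcal B(\ell)\ne\mathcal B(\ell-1)\big)\le C/\ell,\qquad \ell\ge1 .
\end{equation}
For Menger's theorem, Russo's formula and the Harris and BK inequalities we refer to \cite{Grimmett}.

\subsection{Surface tension and flow constant}
Let $\partial\Lambda_n$ be the set of vertices of $\Lambda_n$ with a neighbour outside $\Lambda_n$. Split it into the parts $\{x_1\le0\}$ and $\{x_1>0\}$, and let $\Phi_n^{\rm pin}$ be the maximal number of edge-disjoint open paths in $\Lambda_n$ between the two parts. The \emph{surface tension} and the \emph{flow constant} are
\begin{equation}\label{eq:def}
 \sigma(p):=\lim_{n\to\infty}\frac{-\log\P_p(\Phi_n^{\rm pin}=0)}{(2n)^{d-1}},\qquad
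 \varphi(p):=\lim_{n\to\infty}\frac{\E_p\Phi_n^{\rm pin}}{(2n)^{d-1}} .
\end{equation}
Such limits exist by subadditivity \cite{Cerf,RT}. We do not rely on this, since our bounds hold for both the lower and the upper limits.

The surface tension of percolation goes back to Aizenman, Chayes, Chayes, Fr\"ohlich and Russo \cite{ACCFR}. The flow constant was constructed by Kesten \cite{Kesten}, and Chayes and Chayes \cite{CC} studied its critical behaviour through exponent inequalities. Both quantities are positive for $p>p_c$, as a consequence of the Grimmett--Marstrand theorem \cite{GM}, and Zhang \cite{Zhang} showed that the flow constant vanishes at $p_c$. The quantitative form of \cite{GM} in \cite{DKT} gives lower bounds that are exponentially small in $(p-p_c)^{-2}$. A new approach to the supercritical phase at fixed $p$ was found by Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}.

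The closest earlier work is that of Gu, Hutchcroft and Li \cite{GHL}. For $d\ge9$, and assuming exact asymptotics for $\tau$, they determine the near-critical order of the diffusivity and of the time constant, and the order of the slab thresholds. They renormalise at the correlation length $\xi=(p-p_c)^{-1/2}$ by sprinkling between large critical clusters, and they construct flows of small energy. Their main theorems do not concern $\sigma$ or $\varphi$. At $p_c$ a box of side $n$ contains of order $n^{d-6}$ spanning clusters \cite{Aiz,CHS}. As far as we know, the order of $\sigma$ and $\varphi$ near $p_c$ has not been determined in any dimension $d\ge3$.

\subsection{Main results}
Throughout we write $p=p_c+\eps$.

\begin{theorem}\label{thm:main}
Let $d>6$ and assume \eqref{eq:ass}. There are $c,C,\eps_0>0$ such that for $0<\eps\le\eps_0$,
\[ c\,\eps^{5/2}\le\sigma(p)\le C\eps^{5/2},\qquad c\,\eps^{5/2}\le\varphi(p)\le C\eps^{5/2}. \]
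\end{theorem}

There is also a finite-volume version, which is uniform down to the critical point. Let $T_n=\mathbb Z\times([-n,n]\cap\mathbb Z)^{d-1}$, and let $\Phi_n$ be the maximal number of edge-disjoint open paths in $T_n$ from $\{x_1\le-n\}$ to $\{x_1\ge n\}$. In the nearest-neighbour model these are the left-right crossings of $\Lambda_n$.

\begin{theorem}\label{thm:box}
Let $d>6$ and assume \eqref{eq:ass}. There are $c,C,\eps_0,n_0>0$ such that for $0\le\eps\le\eps_0$ and $n\ge n_0$, with
\[ N:=n^{d-6}+\eps^{5/2}n^{d-1}, \]
we have $cN\le\E_p\Phi_n\le CN$ and
\[ e^{-CN}\le\P_p(\Phi_n=0)\le\P_p(\Phi_n\le cN)\le e^{-cN}. \]
\end{theorem}

In particular, a critical box fails to be crossed with probability $\exp(-\Theta(n^{d-6}))$.

Theorem \ref{thm:main} controls two constants that come from the Wulff construction. On the event $\{|\cC(0)|=\infty\}$, let $\iota_k$ be the minimum of $|\partial^{\rm open}H|/|H|$ over sets $H\ni0$ that have at most $k$ vertices and are connected in the open graph. Here $\partial^{\rm open}H$ is the set of open bonds leaving $H$.

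\begin{corollary}\label{cor:wulff}
Consider the nearest-neighbour model with $d>6$ under \eqref{eq:ass}, for instance with $d\ge11$. For $0<\eps\le\eps_0$, both
\[ -\lim_{k\to\infty}\frac{\log\P_p(k\le|\cC(0)|<\infty)}{k^{(d-1)/d}}
 \qquad\text{and}\qquad \lim_{k\to\infty}k^{1/d}\iota_k \]
lie between $c\,\eps^{3/2+1/d}$ and $C\eps^{3/2+1/d}$. The second statement holds almost surely on $\{|\cC(0)|=\infty\}$.
\end{corollary}

\subsection{Motivation for this work}
Widom's scaling theory \cite{Widom} relates the surface tension exponent to the exponents $\alpha$ and $\nu$ of the free energy and the correlation length: it should equal $2-\alpha-\nu$. The mean-field values $\alpha=-1$ and $\nu=1/2$ give $5/2$, which Theorem \ref{thm:main} confirms.

Hyperscaling would instead give $\sigma\approx\xi^{1-d}$. This is also the lower bound produced by a block argument at scale $\xi$ in which a block fails with a small constant probability. For $d>6$ it is too small by a factor $\xi^{d-6}$. To recover that factor we need blocks that fail with probability $\exp(-c\,\xi^{d-6})$.

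Corollary \ref{cor:wulff} shows a related effect. If the logarithm of the finite-cluster tail depended on $k$ only through the scaling variable $\eps^2k$, then the first limit would have order $\eps^{2-2/d}$. This exponent equals $3/2+1/d$ only when $d=6$.

\subsection{Contribution and strategy of proof}
Our approach has some resemblance to the construction of the bi-infinite incipient cluster by Cabezas, Fribergh, Heydenreich and J\'arai \cite{CFHJ}. They cut a configuration with several arms at a distinguished bond, so that one side is determined and the other is fresh percolation off it. They then show that an additional line in the resulting diagrams can be erased at a bounded cost. We proceed in three steps.

First, we cut a maximal flow at a bond of the minimal cut closest to the sink. The far endpoint of this bond carries a second disjoint arm, and removing that arm gains a factor of order $\eps$. The outcome, Proposition \ref{prop:flow}, is valid on any finite graph and bounds the lower tail of the flow by a disconnection probability. It extends the argument behind the Aizenman--Barsky inequality \cite{AB} from one path to arbitrarily many.

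Second, we bound the disconnection probability. We show that a cluster of large Newtonian capacity in one block acquires large capacity in the next block under sprinkling. The difficulty is that new clusters must avoid everything explored so far. Lemma \ref{lem:SL} removes this obstacle. It is a version of the Simon--Lieb inequality (see \cite{DCT}) for subadditive functionals of a cluster, and it reduces the problem to a single unconditioned cluster. The capacity of that cluster is controlled by the triangle condition. Exploring blocks with local sprinkling is the method of \cite{GM}, and a different capacity was applied to high-dimensional percolation in \cite{ASS}.

Third, for the opposite bounds, we cover all crossings by two-arm events at a randomly marked bond. A two-arm count in a slab of width $\xi$, integrated over $p$, is also used in \cite{GHL} to bound the conductivity.

\subsection{Open problems}
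We do not prove that $\eps^{-5/2}\sigma(p)$ or $\eps^{-5/2}\varphi(p)$ converges. We expect that both do, with limits independent of the direction of the interface, so that the Wulff crystal becomes round as $p\searrow p_c$. It would also be interesting to have a form of Corollary \ref{cor:wulff} that is uniform in $k$.

\subsection{Organisation}
Section \ref{sec:flow} contains the expansion of the flow. In Section \ref{sec:main} we state a growth estimate and a crossing estimate, and deduce the main results from them. These two estimates are proved in Sections \ref{sec:growth} and \ref{sec:arms}. Appendix \ref{sec:aux} contains two routine near-critical bounds.

The letters $c,C$ denote positive constants that depend only on the model and may change between occurrences. We write $C_K$ when there is an additional dependence on $K$.

\section{Expansion of the flow at a cutting bond}\label{sec:flow}

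In this section we work on an arbitrary finite graph with a set $A$ of \emph{sources} and a \emph{sink} $g\notin A$. Each edge $e$ is open with probability $p_e$, independently. Let $F$ be the maximal number of edge-disjoint open paths from $A$ to $g$.

\begin{proposition}\label{prop:flow}
Suppose that $\P(v\lr g)\le m$ for every vertex $v\ne g$. For $t\ge0$, let $\P^t$ be the law obtained by multiplying $p_e$ by $\exp(-t)$ if $e$ is incident to $g$, and by $\exp(-mt)$ otherwise. Then for $t>0$,
\[ \E\big[(1-e^{-t})^F\big]\le\P^t(F=0). \]
\end{proposition}

Simply closing the edges of a minimal cut, as in \cite{ACCFR}, gives this bound with $1-e^{-mt}$ in place of $1-e^{-t}$. We shall have $m$ of order $\eps$, so that argument would lose a factor $\log(1/\eps)$ in the flow.

Call a vertex set $W$ \emph{admissible} if $A\subset W$ and $g\notin W$. Let $\partial W$ be the set of edges with exactly one endpoint in $W$, and let $\mathsf c(W)$ be the number of open edges in $\partial W$. By Menger's theorem, $F$ is the minimum of $\mathsf c$ over admissible sets. Moreover,
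\begin{equation}\label{eq:submod}
 \mathsf c(W\cap W')+\mathsf c(W\cup W')\le\mathsf c(W)+\mathsf c(W').
\end{equation}
Hence there is a smallest minimiser and a largest minimiser. We call the latter $W^*$.

\subsection{Cutting off the source side}
Fix $j\ge1$ and an edge $e$ not incident to $g$. Write $\mathsf c^0$ and $\mathsf c^1$ for the function $\mathsf c$ after $e$ is made closed and open, respectively.

Consider pairs $(S,\Pi)$, where $S$ is admissible, $e\in\partial S$, and $\Pi$ is a set of $j-1$ edges of $\partial S\setminus\{e\}$. Let $v$ be the endpoint of $e$ outside $S$. Let $v_1,\dots,v_{j-1}$ be the endpoints outside $S$ of the edges of $\Pi$, listed with multiplicity. We define three events.
\begin{itemize}
\item $\mathsf L(S,\Pi)$: the open edges of $\partial S\setminus\{e\}$ are exactly those of $\Pi$, and $\mathsf c^0(W)\ge j$ for every admissible $W\subsetneq S$.
\item $\mathsf R_1(S,\Pi)$: there are $j$ edge-disjoint open paths in $S^c$ to $g$, starting from $v_1,\dots,v_{j-1},v$. Paths of length zero are allowed.
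\item $\mathsf R_2(S,\Pi)$: there are $j+1$ such paths, starting from $v_1,\dots,v_{j-1},v,v$.
\end{itemize}
The event $\mathsf L$ depends only on the edges other than $e$ that touch $S$. The events $\mathsf R_1$ and $\mathsf R_2$ depend only on the edges that do not touch $S$.

\begin{lemma}\label{lem:first}
The events $\mathsf L(S,\Pi)\cap\mathsf R_1(S,\Pi)$ are pairwise disjoint. On each of them, $e$ is pivotal for $\{F\ge j\}$.
\end{lemma}

\begin{proof}
Suppose that $\mathsf L\cap\mathsf R_1$ occurs, so that $\mathsf c^0(S)=j-1$. Extend the paths in $\mathsf R_1$ backwards by the edges of $\Pi\cup\{e\}$. They remain edge-disjoint and now start in $S$. Therefore every admissible $W\supset S$ satisfies $\mathsf c^0(W)\ge j-1$ and $\mathsf c^1(W)\ge j$. If $W$ is admissible and $W\not\supset S$, then \eqref{eq:submod} gives
\[ \mathsf c^0(W)\ge\mathsf c^0(W\cap S)+\mathsf c^0(W\cup S)-\mathsf c^0(S)\ge j. \]
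Thus $\min\mathsf c^0=j-1$ and $\min\mathsf c^1=j$, so $e$ is pivotal. Also, $S$ is the smallest minimiser of $\mathsf c^0$. The configuration therefore determines $S$ and $\Pi$.
\end{proof}

\subsection{Removing the second arm}

\begin{lemma}\label{lem:second}
If $F=j$ and $e$ is an open edge of $\partial W^*$, then $\mathsf L(S,\Pi)\cap\mathsf R_2(S,\Pi)$ occurs for some pair $(S,\Pi)$.
\end{lemma}

\begin{proof}
We have $\mathsf c=\mathsf c^1$ and $\mathsf c^0(W^*)=j-1=\min\mathsf c^0$. Let $S\subset W^*$ be the smallest minimiser of $\mathsf c^0$. Since $\mathsf c^1(S)\ge j$, we have $e\in\partial S$. The endpoint of $e$ outside $W^*$ is not in $S$, so it is the vertex $v$. Let $\Pi$ consist of the other open edges of $\partial S$. Then $\mathsf L(S,\Pi)$ occurs.

For $W\subset S^c\setminus\{g\}$, let $o(W)$ be the number of open edges from $W$ to $S^c\setminus W$. Let $a(W)$ be the number of entries of the list $v_1,\dots,v_{j-1},v$ that lie in $W$. Then
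\[ \mathsf c^1(S\cup W)=o(W)+j-a(W). \]
The left side is at least $j$. If $v\in W$, then $S\cup W\not\subset W^*$, so $S\cup W$ is not a minimiser and the left side is at least $j+1$. Hence $o(W)\ge a(W)+I[v\in W]$ for all $W$. By Menger's theorem this is the condition for $\mathsf R_2(S,\Pi)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
The BK inequality gives $\P(\mathsf R_2)\le\P(\mathsf R_1)\P(v\lr g)\le m\P(\mathsf R_1)$. Lemmas \ref{lem:second} and \ref{lem:first} then yield, for $e$ not incident to $g$,
\begin{align*}
 \P(F=j,\ e\text{ open},\ e\in\partial W^*)
 &\le p_e\sum_{(S,\Pi)}\P(\mathsf L(S,\Pi))\,\P(\mathsf R_2(S,\Pi))\\
 &\le m\,p_e\,\P(e\text{ is pivotal for }\{F\ge j\}).
\end{align*}
For $e$ incident to $g$ the same bound holds without the factor $m$, because every open edge of a minimal cut is pivotal.

On $\{F=j\}$ there are exactly $j$ open edges in $\partial W^*$. The hypothesis on $m$ remains true under $\P^t$, by monotonicity. Summing over $e$ and applying Russo's formula, we obtain
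\begin{equation}\label{eq:death}
 j\,\P^t(F=j)\le-\frac{d}{dt}\P^t(F\ge j),\qquad j\ge1,\ t\ge0 .
\end{equation}
For $z\in[0,1]$ let
\[ Q(t,z):=\E^t[z^F]=1-(1-z)\sum_{j\ge1}z^{j-1}\P^t(F\ge j). \]
By \eqref{eq:death}, $\partial_tQ\ge(1-z)\partial_zQ$. Fix $t>0$ and put $z(s)=1-e^{s-t}$ for $s\in[0,t]$. Since $z'=-(1-z)$, the function $s\mapsto Q(s,z(s))$ is non-decreasing. Comparing $s=0$ with $s=t$ proves the claim.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{Bounds on growth and on crossings}
For a finitely supported $\nu\colon\Zd\to[0,\infty)$, write
\[ |\nu|=\sum_x\nu(x),\qquad \tau\nu(y)=\sum_x\tau(y,x)\nu(x),\qquad \cE(\nu)=\sum_y\nu(y)\,\tau\nu(y). \]
For a finite set $Y$, write $\cE(Y)=\sum_{x,y\in Y}\tau(x,y)$ and define the \emph{capacity}
\begin{equation}\label{eq:cap}
 \Capa(Y):=\max\big\{2|\nu|-\cE(\nu):\ \nu\ge0\text{ is supported in }Y\big\}.
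\end{equation}
The maximum is attained because $\cE(\nu)\ge\sum_x\nu(x)^2$. The same inequality shows that $\Capa(Y)\le|Y|$. Clearly $\Capa$ is increasing in $Y$.

Fix an integer scale $r$. For $b\in\Zd$ set
\[ B_b=rb+\{0,\dots,r-1\}^d,\qquad D_b=rb+\Lambda_{5r},\qquad q=p_c-r^{-2}. \]
Let $G\subset\Zd$, and let $\omega$ be percolation with parameter $q$ on the bonds of $G$. A finite random set $S\subset G$ is \emph{explored} if it is a union of $\omega$-clusters and, given the information revealed so far, the bonds of $G$ not touching $S$ are independent with parameter $q$. The union of the $\omega$-clusters that meet a fixed finite set is explored.

\begin{definition}[Growth step]
Let $\|b-b'\|_1=1$ and $D_b\subset G$. A \emph{growth step from $b$ to $b'$ of strength $\kappa$} acts on an explored set $S$ as follows. The bonds of $D_b$ carry new independent Poisson clocks of rate one, which run for time $\kappa r^{-2}$. Whenever the clock of a bond $\{u,v\}$ rings while $u\in S$ and $v\notin S$, the $\omega$-cluster of $v$ is revealed and added to $S$.
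\end{definition}

The set $S$ remains explored during a growth step. We call $S$ \emph{$\delta$-thick at $b$} if $\Capa(S\cap B_b)\ge\delta r^{d-2}$.

\begin{proposition}\label{prop:growth}
There are $\delta_*,c_*,r_0>0$ such that the following hold for $r\ge r_0$.
\begin{itemize}
\item[(i)] Every set containing $B_b$ is $\delta_*$-thick at $b$.
\item[(ii)] Let $\delta,\kappa>0$ and $\delta'=\min\{\delta_*,c_*\kappa\delta\}$. Suppose that $S$ is explored and $\delta$-thick at $b$. Given the past, a growth step from $b$ to $b'$ of strength $\kappa$ makes $S$ $\delta'$-thick at $b'$ with probability at least $1-\exp(-\delta'r^{d-6})$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{prop:cover}
Let $r\ge r_0$, $n\ge4r$ and $p\le p_c+r^{-2}$. Let $X$ be the maximal number of edge-disjoint open paths in $T_n$ from $\{x_1<-3r\}$ to $\{x_1>3r\}$. Then
\[ \E_pX\le Cn^{d-1}r^{-5},\qquad \P_p(X=0)\ge\exp(-Cn^{d-1}r^{-5}). \]
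\end{proposition}

We prove these in Sections \ref{sec:growth} and \ref{sec:arms}. We increase $r_0$ whenever necessary.

\subsection{From growth to flows}
A bond lies in $D_b$ for at most $11^d$ values of $b$. Put $M=2d\cdot11^d$ and $K=M/c_*$.

\begin{lemma}\label{lem:renorm}
Let $r\ge r_0$ and $n\ge20r$. Suppose that either
\[ \text{\rm(a)}\quad p=p_c+Kr^{-2},\qquad\text{or}\qquad\text{\rm(b)}\quad p=p_c\ \text{ and }\ n\le40r . \]
Then $\P_p(\Phi_n\le cn^{d-1}r^{-5})\le\exp(-cn^{d-1}r^{-5})$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a disconnection probability.}
Let $G=T_n\cap\{|x_1|\le2n\}$ and $A=G\cap\{x_1\le-n\}$. Add a vertex $g$ and join it to each vertex of $G\cap\{x_1\ge n\}$ by a \emph{ghost edge}, open with probability $r^{-4}$. The flow $F$ from $A$ to $g$ satisfies $F\le\Phi_n$. By Lemma \ref{lem:near},
\[ \P(v\lr g)\le\E_p\min\{1,r^{-4}|\cC(v)|\}\le m:=C_Kr^{-2}. \]
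Fix the constant $t=\min\{1,1/(2C_K)\}$. Under $\P^t$, lattice bonds are open with probability at least $p-r^{-2}/2$, and ghost edges with probability at least $r^{-4}/3$. Proposition \ref{prop:flow} and Markov's inequality give
\[ \P_p(\Phi_n\le k)\le(1-e^{-t})^{-k}\,\P^t(F=0). \]
It is therefore enough to show that
\begin{equation}\label{eq:goal}
 \P^t(F=0)\le\exp(-cn^{d-1}r^{-5}).
\end{equation}

\emph{Step 2: the coarse lattice.}
Let $\kappa=1/c_*$ in case (a) and $\kappa=1/(2M)$ in case (b). Sample $\omega$ on $G$, and independent clocks on $D_b$ for each ordered pair of neighbours $(b,b')$. Declare a bond open if it is $\omega$-open or if one of its clocks rings by time $\kappa r^{-2}$. Bonds are then open independently, each with probability at most
\[ q+M\kappa r^{-2}\le p-r^{-2}/2 . \]
Open the ghost edges independently with probability $r^{-4}/3$. By monotonicity, it suffices to bound the probability that $A$ is not connected to $g$ in this configuration.

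Put $m_1=\lceil n/r\rceil+1$ and $m_2=\lfloor n/r\rfloor-5$. Then $m_2\ge n/(2r)$ and $m_1\le2m_2$. Consider the sites $b$ with $|b_1|\le m_1$ and $|b_i|\le m_2$ for $i\ge2$. They all satisfy $D_b\subset G$. Moreover $B_b\subset A$ if $b_1=-m_1$, and $B_b\subset\{x_1\ge n\}$ if $b_1=m_1$.

Start with $S$ equal to the union of the $\omega$-clusters that meet $A$. This set is $\delta_*$-thick at every site with $b_1=-m_1$. After any sequence of growth steps for distinct pairs, every vertex of $S$ is joined to $A$ by open bonds.

If $b_1=m_1$ and $S$ is $\delta$-thick at $b$, then $|S\cap B_b|\ge\delta r^{d-2}$. The \emph{ghost test} at $b$ succeeds if some ghost edge at $S\cap B_b$ is open, in which case $A$ is connected to $g$. The blocks $B_b$ are disjoint, so this test fails with conditional probability at most $\exp(-\delta r^{d-6}/3)$.

\emph{Step 3: case (b).}
Perform the $2m_1\le82$ growth steps along the first coordinate axis, followed by one ghost test. The thickness guaranteed by Proposition \ref{prop:growth} stays above a positive constant. So the probability that one of these operations fails is at most $83\exp(-cr^{d-6})$. This gives \eqref{eq:goal}, since $n\le40r$ and $r\ge r_0$.

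\emph{Step 4: case (a).}
Now $c_*\kappa=1$, so we may take $\delta=\delta'=\delta_*$ in every step. Add a last layer of sites with $b_1=m_1+1$. Declare the sites with $b_1=-m_1$ \emph{reached}. As long as some untested coarse edge joins a reached site $b$ to an unreached site $b'$, test the first such edge in a fixed order.
\begin{itemize}
\item If $b'$ is in the last layer, perform the ghost test at $b$. Declare $b'$ reached if it succeeds, and stop.
\item Otherwise perform the growth step from $b$ to $b'$. Declare $b'$ reached if $S$ is then $\delta_*$-thick at $b'$.
\end{itemize}
Since $S$ only grows, it stays $\delta_*$-thick at reached sites. Each coarse edge is tested at most once, and fails with conditional probability at most $\rho:=\exp(-\delta_*r^{d-6}/3)$. Hence, for any fixed set $\Gamma$ of coarse edges, the probability that all of them are tested and fail is at most $\rho^{|\Gamma|}$.

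If $A$ is not connected to $g$, then no site of the last layer is reached. When the procedure ends, every edge between a reached and an unreached site has then been tested and has failed. Fix $(b_3,\dots,b_d)$. By planar duality, the corresponding rectangle contains a self-avoiding dual path from top to bottom that crosses only failed edges. Such a path has length at least $2m_2+1$ and has $2m_1+1$ possible starting points.

The $(2m_2+1)^{d-2}$ rectangles have disjoint edge sets. A union bound over the choice of one dual path in each rectangle gives, for $r\ge r_0$,
\[ \P^t(F=0)\le\Big((2m_1+1)\sum_{\ell\ge2m_2+1}(3\rho)^\ell\Big)^{(2m_2+1)^{d-2}}\le\rho^{\,m_2(2m_2+1)^{d-2}} . \]
This is at most $\exp(-cr^{d-6}(n/r)^{d-1})$, which is \eqref{eq:goal}.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:box}]
Suppose first that $\eps>0$ and $n\ge20r$, where $r=\lceil(K/\eps)^{1/2}\rceil$. Then $p\ge p_c+Kr^{-2}$ and $n^{d-1}r^{-5}\ge cN$, and we apply Lemma \ref{lem:renorm}(a). In all other cases $N\le Cn^{d-6}$, and we apply Lemma \ref{lem:renorm}(b) with $r=\lfloor n/20\rfloor$. In both cases $r\ge r_0$, provided that $\eps_0$ is small and $n_0$ is large. Since $\Phi_n$ is increasing in the configuration, we get $\P_p(\Phi_n\le cN)\le e^{-cN}$. This also gives the lower bound on $\E_p\Phi_n$.

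For the remaining two bounds, apply Proposition \ref{prop:cover} with $r=\lfloor\min\{\eps^{-1/2},n/4\}\rfloor$. We have $\Phi_n\le X$ and $n^{d-1}r^{-5}\le CN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $n>L$, every path counted by $\Phi_n$ contains a path in $\Lambda_n$ between the two parts of $\partial\Lambda_n$. So $\Phi_n\le\Phi_n^{\rm pin}$, and the lower bounds follow from Theorem \ref{thm:box}.

For the upper bounds let $r=\lfloor\eps^{-1/2}\rfloor$. Let $\Gamma$ be the set of bonds touching $\partial\Lambda_n\cap\{|x_1|\le3r\}$, so that $|\Gamma|\le Crn^{d-2}$ for large $n$. A path between the two parts of $\partial\Lambda_n$ either uses a bond of $\Gamma$ or runs from $\{x_1<-3r\}$ to $\{x_1>3r\}$. Therefore $\Phi_n^{\rm pin}\le|\Gamma|+X$, and by the Harris inequality
\[ \P_p(\Phi_n^{\rm pin}=0)\ge(1-p)^{|\Gamma|}\,\P_p(X=0). \]
Apply Proposition \ref{prop:cover} and let $n\to\infty$.
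\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wulff}]
For a norm $\mathsf n$ on $\mathbb R^d$, let $\mathcal I(\mathsf n)$ be the minimum, over sets of finite perimeter and volume $1/\theta(p)$, of the boundary integral of $\mathsf n$ applied to the unit normal.

Cerf \cite{Cerf} proved that the first limit equals $\mathcal I(\mathsf n)$, where $\mathsf n$ is the direction-dependent surface tension. Dembin \cite{Dembin} proved that the second equals $\mathcal I(\mathsf n)$, where $\mathsf n$ is the direction-dependent flow constant. These norms are invariant under the lattice symmetries, and their values at $e_1$ are $\sigma(p)$ and $\varphi(p)$.

Symmetry and convexity give $\mathsf n(e_1)\|x\|_\infty\le\mathsf n(x)\le\mathsf n(e_1)\|x\|_1$. By the isoperimetric inequality, $\mathcal I(\mathsf n)$ is comparable to $\mathsf n(e_1)\theta(p)^{-(d-1)/d}$. Finally, $\nabla<\infty$ implies $c\eps\le\theta(p)\le C\eps$ \cite{AB,BA}, and Theorem \ref{thm:main} completes the proof.
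\end{proof}

\begin{remark}
Run the tests of Step 4 on the coarse lattice $\mathbb Z^2\times\{0\}^{d-2}$, inside the slab $G=\mathbb Z^2\times\{-5r,\dots,5r\}^{d-2}$, starting from the clusters that meet $B_0$. The reached set is finite with probability at most $\sum_{\ell\ge4}\ell(3\rho)^\ell<1$. Hence $p_c(G)\le p_c+Kr^{-2}$. This extends the upper bound on slab thresholds in \cite{GHL} from $d\ge9$ to all $d>6$ under \eqref{eq:ass}.
\end{remark}

\section{A framework for growing an explored set}\label{sec:growth}

In this section we prove Proposition \ref{prop:growth}. We abbreviate $B=B_b$, $B'=B_{b'}$ and $D=D_b$. We often use the following consequence of \eqref{eq:ass}:
\begin{equation}\label{eq:sum}
 \sum_{y\in D}\tau(x,y)\le Cr^2,\qquad x\in D .
\end{equation}

\subsection{Capacity}
A maximiser in \eqref{eq:cap} is called an \emph{equilibrium measure} of $Y$.

\begin{lemma}\label{lem:cap}
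Let $Y,Y'$ be finite, and let $\nu$ be an equilibrium measure of $Y$.
\begin{itemize}
\item[(i)] We have $|\nu|=\cE(\nu)=\Capa(Y)$. Also $\tau\nu\ge1$ on $Y$, and $\tau\nu\le C$ on $\Zd$.
\item[(ii)] $\Capa(Y\cup Y')\le\Capa(Y)+\Capa(Y')$.
\item[(iii)] If $\tau\nu\le1/2$ on $Y'$, then $\Capa(Y\cup Y')\ge\Capa(Y)+\frac14\Capa(Y')$.
\item[(iv)] $\Capa(Y)\ge2a|Y|-a^2\cE(Y)$ for every $a\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The first-order conditions say that $\tau\nu\ge1$ on $Y$, with equality on the support of $\nu$. This gives $\cE(\nu)=|\nu|=\Capa(Y)$. For the upper bound we may assume that $\nu\ne0$. Given $u\in\Zd$, let $x$ be a point of the support nearest to $u$. Then $\langle x-y\rangle\le2\langle u-y\rangle$ for every $y$ in the support. So \eqref{eq:ass} gives $\tau\nu(u)\le C\tau\nu(x)=C$.

(ii) Split a measure on $Y\cup Y'$ into a part $\nu_1$ on $Y$ and a part $\nu_2$ on $Y'$. Then use $\cE(\nu_1+\nu_2)\ge\cE(\nu_1)+\cE(\nu_2)$.

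(iii) Let $\nu'$ be an equilibrium measure of $Y'$, and insert $\nu+\nu'/2$ in \eqref{eq:cap}. The value obtained is
\[ \Capa(Y)+|\nu'|-\sum_y\nu'(y)\tau\nu(y)-\tfrac14\cE(\nu')\ge\Capa(Y)+\tfrac14|\nu'| . \]

(iv) Insert the measure with mass $a$ at every point of $Y$.
\end{proof}

\subsection{An expansion for subadditive functionals}
For $S\subset\Zd$, let $\partial_DS$ be the set of oriented bonds $(u,v)$ with $u\in D\cap S$ and $v\in D\setminus S$.

\begin{lemma}\label{lem:SL}
Let $\Psi\ge0$ be a function on the subsets of $D$ such that $\Psi(\varnothing)=0$ and $\Psi(Y\cup Y')\le\Psi(Y)+\Psi(Y')$. For every set $S$ and every $x\in D\cap S$,
\[ \E_q\,\Psi\big(\cC_D(x)\setminus S\big)\le\sum_{(u,v)\in\partial_DS}\tau(x,u)\,\E_q\,\Psi\big(\cC_{D\setminus S}(v)\big). \]
\end{lemma}

\begin{proof}
The set $\cC_D(x)\setminus S$ is a disjoint union of clusters of the open graph on $D\setminus S$. Let $Y$ be one of them. Follow an open path in $D$ from $x$ until it first enters $Y$, along a bond $(u,v)$. Then $u\in S$, since otherwise $u$ would belong to $Y$. The part of the path from $x$ to $u$ avoids $Y$. By subadditivity,
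\[ \Psi\big(\cC_D(x)\setminus S\big)\le\sum_{(u,v)\in\partial_DS}\Psi\big(\cC_{D\setminus S}(v)\big)\,I\big[x\lr u\text{ in }D\setminus\cC_{D\setminus S}(v)\big]. \]
The event $\{\cC_{D\setminus S}(v)=Y\}$ depends only on bonds touching $Y$. Given this event, $x$ is connected to $u$ in $D\setminus Y$ with probability at most $\P_q(x\lr u)\le\tau(x,u)$. Taking expectations finishes the proof.
\end{proof}

The cluster $\cC_D(x)$ on the left does not have to avoid $S$. We can therefore estimate it by ordinary diagrams.

\subsection{Reduction of the diagrams}

\begin{lemma}\label{lem:free}
Let $r\ge r_0$, $x\in B$ and $U\subset B'$ with $|U|\ge r^d/2$. Then
\[ \E_q\min\big\{r^4,\Capa(\cC_D(x)\cap U)\big\}\ge cr^2 . \]
\end{lemma}

\begin{proof}
Put $Y=\cC_D(x)\cap U$. Lemma \ref{lem:two} gives $\E_q|Y|\ge cr^2$. By the tree-graph inequality \cite{AN},
\[ \P_q(y,z\in\cC_D(x))\le\sum_{w\in D}\tau(x,w)\tau(w,y)\tau(w,z). \]
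Summing over $y,z\in U$ and using \eqref{eq:sum} three times gives $\E_q|Y|^2\le Cr^6$.

The energy $\cE(Y)$ adds a line from $y$ to $z$ to this diagram. The line closes a triangle at $w$, which can be erased at the cost of a constant:
\[ \E_q\cE(Y)\le\sum_{w\in D}\tau(x,w)\sum_{y,z}\tau(w,y)\tau(y,z)\tau(z,w)\le C\nabla r^2 . \]

For $a\ge0$ we have $r^4\ge2a|Y|-a^2r^{-4}|Y|^2$. Together with Lemma \ref{lem:cap}(iv), this shows that
\[ \min\{r^4,\Capa(Y)\}\ge2a|Y|-a^2\big(\cE(Y)+r^{-4}|Y|^2\big). \]
The expectation of the right side is at least $(2ac-a^2C)r^2$. Take $a=c/C$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:growth}}
By \eqref{eq:sum}, $\cE(B)\le Cr^{d+2}$. Optimising in Lemma \ref{lem:cap}(iv) gives $\Capa(B)\ge cr^{d-2}$. This proves (i) for all small $\delta_*$.

For (ii), condition on the past. During the growth step, $(S_t)$ is a continuous-time Markov chain. For each $(u,v)\in\partial_DS$, it jumps at rate one from $S$ to $S\cup\cC_{G\setminus S}(v)$, where the added cluster is sampled from $\P_q$. We bound the action of its generator $\mathcal L$ on
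\[ f(S):=\exp\big(-r^{-4}\Capa(S\cap B')\big). \]

Fix a state $S$ that is $\delta$-thick at $b$ and is not $\delta_*$-thick at $b'$. Let $\nu$ be an equilibrium measure of $S\cap B'$, and let
\[ U=\{y\in B':\tau\nu(y)\le1/2\}. \]
By \eqref{eq:sum}, $\sum_{y\in B'}\tau\nu(y)\le Cr^2|\nu|\le C\delta_*r^d$. We now fix $\delta_*$ so small that this forces $|U|\ge r^d/2$. Note that $U\cap S=\varnothing$, by Lemma \ref{lem:cap}(i). Define
\[ \Psi(Y):=\min\{r^4,\Capa(Y\cap U)\}. \]
This function is subadditive by Lemma \ref{lem:cap}(ii), and $\Psi(Y\setminus S)=\Psi(Y)$.

Let $\mu$ be an equilibrium measure of $S\cap B$. Multiply the inequality of Lemma \ref{lem:SL} by $\mu(x)$ and sum over $x$. Since $\tau\mu\le C$, Lemma \ref{lem:free} yields
\begin{equation}\label{eq:drift}
 \sum_{(u,v)\in\partial_DS}\E_q\Psi\big(\cC_{D\setminus S}(v)\big)
 \ge c\sum_x\mu(x)\,\E_q\Psi\big(\cC_D(x)\big)\ge c\,r^2|\mu|\ge c\,\delta r^d .
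\end{equation}

The cluster added at $(u,v)$ contains $\cC_{D\setminus S}(v)$. By Lemma \ref{lem:cap}(iii), the jump increases $\Capa(S\cap B')$ by at least $\frac14\Psi(\cC_{D\setminus S}(v))$. We have $\Psi\le r^4$, and $e^{-s}\le1-s/2$ for $s\in[0,1]$. Hence \eqref{eq:drift} gives
\[ \mathcal Lf(S)\le-\frac{f(S)}{8r^4}\sum_{(u,v)\in\partial_DS}\E_q\Psi\big(\cC_{D\setminus S}(v)\big)\le-2c_*\delta r^{d-4}f(S) \]
for a constant $c_*>0$.

Let $\vartheta$ be the first time at which $S_t$ is $\delta'$-thick at $b'$. The process increases and $\delta'\le\delta_*$, so the last bound applies at all times before $\vartheta$. Therefore
\[ f(S_{t\wedge\vartheta})\exp\big(2c_*\delta r^{d-4}(t\wedge\vartheta)\big) \]
is a supermartingale, with initial value at most $1$. On $\{\vartheta>t\}$ we have $f(S_t)\ge\exp(-\delta'r^{d-6})$. Taking $t=\kappa r^{-2}$ gives
\[ \P(\vartheta>\kappa r^{-2})\le\exp\big((\delta'-2c_*\kappa\delta)r^{d-6}\big)\le\exp(-\delta'r^{d-6}). \]
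This proves (ii). \qed

\section{Bounding crossings in terms of two-arm events}\label{sec:arms}

We now prove Proposition \ref{prop:cover}. We may assume that $r_0\ge\max\{L,3\}$ and $p_c+r_0^{-2}<1$.

Give each bond $e$ a \emph{mark} $\zeta_e$, uniform on $[0,1]$ and independent of everything else. An \emph{arm} from $u$ is an open path from $u$ that leaves $u+\Lambda_{r/3}$. Let $E_e$ be the event that $e$ is open and that, for one of its two orientations $(u,v)$, there are edge-disjoint arms from $u$ and from $v$ such that
\begin{itemize}
\item neither arm uses $e$, and
\item all marks on the arm from $u$ exceed $\zeta_e$.
\end{itemize}
Let $\mathsf S$ be the set of bonds with both endpoints in $T_n\cap\{|x_1|\le2r\}$. Then $|\mathsf S|\le Crn^{d-1}$.

\begin{lemma}\label{lem:cover}
Almost surely, every self-avoiding open path $\gamma$ in $T_n$ from $\{x_1<-3r\}$ to $\{x_1>3r\}$ contains a bond $e\in\mathsf S$ for which $E_e$ occurs.
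\end{lemma}

\begin{proof}
Let $\gamma'$ be the part of $\gamma$ that ends at the first vertex with $x_1\ge r$ and starts at the last earlier vertex with $x_1\le-r$. Its bonds lie in $\mathsf S$. Let $e$ be the bond of $\gamma'$ with the smallest mark.

Removing $e$ leaves two pieces of $\gamma'$, whose displacements in the first coordinate add up to at least $2r-L\ge r$. One of them thus has displacement at least $r/2$. It is an arm from an endpoint $u$ of $e$, and its marks exceed $\zeta_e$. From the other endpoint $v$, follow $\gamma$ away from $e$. This path reaches $\{|x_1|>3r\}$, so it is an arm from $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Write $\pi(s)=\P_s(\cC(0)\not\subset\Lambda_{r/3})$. Given the marks, apply the BK inequality to the bond $e$ and the two arms. Then average over the marks. Given $\zeta_e=y$, each other bond is open with a mark exceeding $y$ with probability $p(1-y)$. By Lemma \ref{lem:near},
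\[ \P(E_e)\le2p\,\pi(p)\int_0^1\pi(p(1-y))\,dy=2\pi(p)\int_0^p\pi(s)\,ds\le Cr^{-6}. \]
Lemma \ref{lem:cover} gives $X\le\sum_{e\in\mathsf S}I[E_e]$, and hence $\E_pX\le Cn^{d-1}r^{-5}$.

Given the marks, the events $E_e$ are increasing and have probability at most $p\le p_c+r_0^{-2}<1$. In this range $1-y\ge e^{-Cy}$. The Harris and Jensen inequalities now give
\[ \P_p(X=0)\ge\E\prod_{e\in\mathsf S}\big(1-\P(E_e\mid\zeta)\big)\ge\exp\Big(-C\sum_{e\in\mathsf S}\P(E_e)\Big)\ge\exp(-Cn^{d-1}r^{-5}). \qedhere \]
\end{proof}

\appendix
\section{Auxiliary bounds}\label{sec:aux}

\begin{lemma}\label{lem:near}
Let $K\ge0$, $r\ge3$ and $p\le\min\{1,p_c+Kr^{-2}\}$. With $\pi(s)=\P_s(\cC(0)\not\subset\Lambda_{r/3})$,
\[ \E_p\min\{1,r^{-4}|\cC(0)|\}\le C_Kr^{-2},\qquad \pi(p)\le C_Kr^{-2},\qquad \int_0^p\pi(s)\,ds\le C_Kr^{-4}. \]
\end{lemma}

\begin{proof}
By monotonicity we may assume that $p\ge p_c$. Obtain a critical configuration by keeping each open bond with probability $p_c/p$. A given open path of at most $\ell=r^2$ bonds survives with probability at least $e^{-K/p_c}$, and a surviving geodesic is still a geodesic. So \eqref{eq:int} and \eqref{eq:arm} imply
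\[ \E_p|\mathcal B(\ell)|\le C_Kr^2,\qquad \P_p\big(\mathcal B(\ell)\ne\mathcal B(\ell-1)\big)+\P_p\big(\mathcal B(\ell)\not\subset\Lambda_{r/3}\big)\le C_Kr^{-2}. \]
Since $\cC(0)=\mathcal B(\ell)$ whenever $\mathcal B(\ell)=\mathcal B(\ell-1)$, the first two claims follow.

In the integral, the range $[p_c,p]$ contributes at most $Kr^{-2}\pi(p)$. By \eqref{eq:arm}, the range $[p_c/2,p_c]$ contributes at most $Cr^{-2}\int_0^\infty e^{-cr\sqrt y}\,dy\le Cr^{-4}$. As $\pi$ is increasing, the range $[0,p_c/2]$ contributes no more than that.
\end{proof}

\begin{lemma}\label{lem:two}
Let $r\ge r_0$, $q=p_c-r^{-2}$ and $\|b-b'\|_1=1$. For $x\in B_b$ and $y\in B_{b'}$,
\[ \P_q\big(y\in\cC_{D_b}(x)\big)\ge cr^{2-d}. \]
\end{lemma}

\begin{proof}
Let $J=\{y\in\cC_{D_b}(x)\}$. Since $y-x\in\Lambda_{2r}$ and $x+\Lambda_{4r}\subset D_b$, \eqref{eq:CH} gives $\P_{p_c}(J)\ge c\langle x-y\rangle^{2-d}$. On $J$, let $\ell$ be the length of a shortest open path from $x$ to $y$ in $D_b$. By the BK inequality and \eqref{eq:conv},
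\[ \E_{p_c}[\ell\,I[J]]\le\sum_z\tau(x,z)\tau(z,y)\le C\langle x-y\rangle^{4-d}. \]
Thus $\E_{p_c}[\ell\mid J]\le Cr^2$. Keep each open bond with probability $q/p_c$. Jensen's inequality gives
\[ \P_q(J)\ge\P_{p_c}(J)\,\E_{p_c}\big[(q/p_c)^\ell\mid J\big]\ge\P_{p_c}(J)\,(q/p_c)^{Cr^2}\ge cr^{2-d}. \qedhere \]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aiz} M.~Aizenman. On the number of incipient spanning clusters. \emph{Nuclear Phys. B} 485 (1997).

\bibitem{AB} M.~Aizenman and D.~J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108 (1987).

\bibitem{ACCFR} M.~Aizenman, J.~T. Chayes, L.~Chayes, J.~Fr\"ohlich and L.~Russo. On a sharp transition from area law to perimeter law in a system of random surfaces. \emph{Comm. Math. Phys.} 92 (1983).

\bibitem{AN} M.~Aizenman and C.~M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36 (1984).

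\bibitem{ASS} A.~Asselah, B.~Schapira and P.~Sousi. Capacity in high dimensional percolation. Preprint (2025).

\bibitem{BA} D.~J. Barsky and M.~Aizenman. Percolation critical exponents under the triangle condition. \emph{Ann. Probab.} 19 (1991).

\bibitem{CFHJ} M.~Cabezas, A.~Fribergh, M.~Heydenreich and A.~A. J\'arai. Bi-infinite incipient cluster in high dimensions. arXiv:2506.06559 (2025).

\bibitem{Cerf} R.~Cerf. \emph{The Wulff crystal in Ising and percolation models}. Lecture Notes in Mathematics 1878, Springer (2006).

\bibitem{CH} S.~Chatterjee and J.~Hanson. Restricted percolation critical exponents in high dimensions. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{CHS} S.~Chatterjee, J.~Hanson and P.~Sosoe. Subcritical connectivity and some exact tail exponents in high dimensional percolation. \emph{Comm. Math. Phys.} 403 (2023).

\bibitem{CC} J.~T. Chayes and L.~Chayes. Bulk transport properties and exponent inequalities for random resistor and flow networks. \emph{Comm. Math. Phys.} 105 (1986).

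\bibitem{Dembin} B.~Dembin. Existence of the anchored isoperimetric profile in supercritical bond percolation in dimension two and higher. \emph{ALEA} 17 (2020).

\bibitem{DERST} S.~Diskin, P.~Easo, R.~R. Radhakrishnan, B.~Sudakov and V.~Tassion. Supercritical sharpness of percolation. arXiv:2603.03257 (2026).

\bibitem{DKT} H.~Duminil-Copin, G.~Kozma and V.~Tassion. Upper bounds on the percolation correlation length. In \emph{In and out of equilibrium 3}, Birkh\"auser (2021).

\bibitem{DCT} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343 (2016).

\bibitem{FH} R.~Fitzner and R.~van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.} 22 (2017).

\bibitem{Grimmett} G.~Grimmett. \emph{Percolation}. Second edition, Springer (1999).

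\bibitem{GM} G.~Grimmett and J.~Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430 (1990).

\bibitem{GHL} C.~Gu, T.~Hutchcroft and X.~Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115 (2026).

\bibitem{Hara} T.~Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. \emph{Ann. Probab.} 36 (2008).

\bibitem{HHS} T.~Hara, R.~van der Hofstad and G.~Slade. Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models. \emph{Ann. Probab.} 31 (2003).

\bibitem{HMS} T.~Hutchcroft, E.~Michta and G.~Slade. High-dimensional near-critical percolation and the torus plateau. \emph{Ann. Probab.} 51 (2023).

\bibitem{Kesten} H.~Kesten. Surfaces with minimal random weights and maximal flows: a higher dimensional version of first-passage percolation. \emph{Illinois J. Math.} 31 (1987).

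\bibitem{KN09} G.~Kozma and A.~Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178 (2009).

\bibitem{KN11} G.~Kozma and A.~Nachmias. Arm exponents in high dimensional percolation. \emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem{RT} R.~Rossignol and M.~Th\'eret. Lower large deviations and laws of large numbers for maximal flows through a box in first passage percolation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 46 (2010).

\bibitem{Widom} B.~Widom. Surface tension and molecular correlations near the critical point. \emph{J. Chem. Phys.} 43 (1965).

\bibitem{Zhang} Y.~Zhang. Critical behavior for maximal flows on the cubic lattice. \emph{J. Stat. Phys.} 98 (2000).

\end{thebibliography}

\end{document}
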